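\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathcal R}
\newcommand{\CC}{\mathcal C}
\newcommand{\EE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\ee}{\mathbf e}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ps}{\partial_s}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem*{nb}{Remark}

\title{\bf On the size of the singular part of the blow-up surface for semilinear wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

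\begin{document}
\maketitle

\begin{abstract}
We study an arbitrary blow-up solution of the focusing subconformal wave equation in $N\ge2$ dimensions. Merle and Zaag proved that the set $\RR_0$ of non-characteristic points with ODE profile is open and stable, and that the blow-up surface is $C^1$ there. They left open whether $\RR_0$ can be empty. We show that the complement of $\RR_0$ has Minkowski dimension at most $N-1$, and that its non-characteristic part has Hausdorff dimension at most $N-2$. Both bounds are attained. We also show that a point lies in $\RR_0$ if its local energy is less than twice that of the ODE profile, or if the solution is bounded on one side near it.
\end{abstract}

\section{Introduction}

This paper deals with blow-up for the equation
\begin{equation}\label{equ}
\partial_t^2u=\Delta u+|u|^{p-1}u,\qquad (u(0),\partial_tu(0))\in H^1\times L^2(\R^N),
\end{equation}
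in the subconformal range
\begin{equation}\label{condp}
N\ge2,\qquad 1<p<\frac{N+3}{N-1}.
\end{equation}
We set $\beta=\frac2{p-1}$ and $\alpha=\beta-\frac{N-1}2$. The upper bound on $p$ means that $\alpha>0$.

Throughout, $u$ is a solution which blows up in finite time. Its maximal domain is $D=\{(x,t)\mid 0\le t<T(x)\}$, where $T$ is positive and $1$-Lipschitz. The graph $\Gamma$ of $T$ is the blow-up surface. A point $x_0$ is \emph{non-characteristic} if, for some $\delta_0<1$,
\[
T(x)\ge T(x_0)-\delta_0|x-x_0|\quad\mbox{for $x$ near $x_0$}.
\]
The set of these points is denoted by $\RR$.

Given $X=(x_0,T_0)$ with $0<T_0\le T(x_0)$, the similarity variables are
\[
w_X(y,s)=(T_0-t)^\beta u(x,t),\qquad y=\frac{x-x_0}{T_0-t},\qquad s=-\log(T_0-t),
\]
and we write $w_{x_0}$ when $X\in\Gamma$. For $|y|<1$, the function $w=w_X$ solves
\begin{equation}\label{eqw}
\ps^2w-\cL w+\beta(\beta+1)w-|w|^{p-1}w=-(2\beta+1)\ps w-2y\cdot\nabla\ps w,
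\end{equation}
where $\cL w=\rho^{-1}\dv(\rho\nabla w-\rho(y\cdot\nabla w)y)$ and $\rho=(1-|y|^2)^\alpha$. Integrals in $y$ are always taken over the unit ball. Put
\[
A(w)=\int\big(|\nabla w|^2-(y\cdot\nabla w)^2+\beta(\beta+1)w^2\big)\rho\,dy,\qquad P(w)=\int|w|^{p+1}\rho\,dy .
\]
The energy space $\cH$ is normed by $\|(q_1,q_2)\|_\cH^2=A(q_1)+\int q_2^2\rho\,dy$. Antonini and Merle \cite{AM} found the Lyapunov functional
\[
E(w(s))=\frac12\int(\ps w)^2\rho\,dy+\frac12A(w)-\frac1{p+1}P(w).
\]
The Lorentz transforms of the space-independent solution of \eqref{equ} give the solitons
\[
\kappa(d,y)=\kappa_0\frac{(1-|d|^2)^{\beta/2}}{(1+d\cdot y)^\beta},\qquad |d|<1,\quad \kappa_0^{p-1}=\beta(\beta+1).
\]
They all have the same energy $E_*=E(\kappa_0)$. As in \cite{MZ15}, let
\[
\RR_0=\{x\in\RR\mid (w_x(s),\ps w_x(s))\to\pm(\kappa(d),0)\mbox{ in $\cH$ as $s\to\infty$, for some }|d|<1\}.
\]
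We call the points of $\RR_0$ \emph{regular} and those of $\Sigma=\R^N\setminus\RR_0$ \emph{singular}, and we use the same words for the corresponding points of $\Gamma$.

\bigskip

We first recall what is known; see also Zaag's survey \cite{Z26}.

When $N=1$, Merle and Zaag \cite{MZ07,MZ08,MZ12a,MZ12b} proved that $\RR_0=\RR$ and that $\Sigma$ is discrete. At a characteristic point, $w_x$ splits into $k\ge2$ solitons and its energy tends to $kE_*$. C\^ote and Zaag \cite{CZ} showed that every $k\ge2$ occurs.

When $N\ge2$, the blow-up rate at non-characteristic points is known \cite{MZ03,MZ05} (see also \cite{KSV}), and radial solutions are understood away from the origin \cite{MZ11}. Caffarelli and Friedman \cite{CF} obtained a $C^1$ blow-up surface for $N\le3$ under assumptions on the data. Solutions with a prescribed spacelike blow-up surface are constructed in \cite{CMZ,KL}. The stability of ODE blow-up is studied in \cite{DS}, and at high regularity by Kadar and Li \cite{KL}. The result closest to ours is the following.

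\begin{thmA}[Merle and Zaag {\cite[Theorems 1 and 2]{MZ15}}]\ \\
(i) The set $\RR_0$ is open and $T$ is of class $C^1$ on $\RR_0$.\\
(ii) If $x_0\in\RR_0$, there is $\epsilon>0$ such that every solution whose data are $\epsilon$-close to those of $u$ in $H^1\times L^2$ blows up, and all points of $B(x_0,\epsilon)$ are regular for it.
\end{thmA}

This statement is conditional. It is left open in \cite{MZ15} whether a general solution has a single regular point, and the solitons are conjectured there to be the only generic profiles. The obstacle is that the stationary solutions of \eqref{eqw} are not classified when $N\ge2$. Our main result needs no classification of that kind, and no assumption on $u$.

\begin{thm}[Size of the singular set]\label{th1}
For every blow-up solution of \eqref{equ}--\eqref{condp}:\\
(i) $|T(x)-T(x')|<|x-x'|$ whenever $x\ne x'$.\\
(ii) For every ball $\mathcal O\subset\R^N$ and every $\epsilon>0$, there is $C$ such that, for all $r\in(0,1)$, the set $\Sigma\cap\mathcal O$ can be covered by $Cr^{-(N-1)-\epsilon}$ balls of radius $r$.\\
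In particular, $\RR_0$ is open, dense and of full measure, and $T$ is $C^1$ outside a closed set of Hausdorff dimension at most $N-1$.
\end{thm}

\begin{nb}
The exponent $N-1$ is optimal. Take a one-dimensional solution with a characteristic point \cite{MZ12a}, view it as a function of $x\in\R^N$, and cut off its data far away. Then $\Sigma$ contains a disc of dimension $N-1$.
\end{nb}

\begin{nb}
We do not prove that $\Sigma$ has locally finite $(N-1)$-dimensional measure, which would be the exact analogue of \cite{MZ12b} and of Vel\'azquez's theorem \cite{V} for the heat equation. We do not treat the conformal exponent either.
\end{nb}

Among non-characteristic points, we gain one more dimension.

\begin{thm}[Non-characteristic singular points]\label{th2}
The set $\RR\setminus\RR_0$ has Hausdorff dimension at most $N-2$, and it is at most countable if $N=2$. For every $(N,p)$ satisfying \eqref{condp}, there is a solution for which it contains a disc of dimension $N-2$.
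\end{thm}

\begin{nb}
Theorem \ref{th2} conflicts with one published statement. For $N=2$, the paper \cite{MZ18} constructs a solution which is odd across the bisectrices of the axes, and its Theorem 1(A) asserts that the origin is an isolated characteristic point. By oddness, no point of a bisectrix is in $\RR_0$. Theorem \ref{th2} therefore implies that all but countably many of these points are characteristic. The reason is that, at most points of a curve in $\RR$, the profile must be invariant along the curve, hence one-dimensional, and no soliton is odd. We conclude that this assertion of \cite{MZ18} cannot hold, although we have not located the gap in its proof. Nothing from \cite{MZ18} is used below.
\end{nb}

Our third result replaces the two hypotheses of Theorem A, on the geometry and on the profile, by simpler conditions.

\begin{thm}[Two criteria for regularity]\label{th3}
A point $x_0\in\R^N$ belongs to $\RR_0$ in each of the following cases:\\
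(i) $E(w_{x_0}(s))<2E_*$ for some $s\ge-\log T(x_0)$;\\
(ii) $u$ is bounded from below, or from above, near the vertex of the backward light cone of $(x_0,T(x_0))$.\\
In particular, if $u\ge0$, then $\RR_0=\R^N$ and $T\in C^1(\R^N)$.
\end{thm}

\begin{nb}
Condition (i) is also necessary, and the two-soliton solutions of \cite{CZ} show that the constant $2$ cannot be increased. For $N=1$, the absence of characteristic points for nonnegative solutions is proved in \cite{MZ12a}.
\end{nb}

Finally, the solitons are indeed the only generic profiles, in the following sense.

\begin{coro}[Genericity with respect to initial data]\label{cor}
Fix $x_0\in\R^N$. The data whose solution blows up with $x_0\in\RR_0$ form an open subset of $H^1\times L^2$, which is dense in the set of all blow-up data.
\end{coro}

The proofs follow the dimension reduction of Federer \cite{Fe} and White \cite{W}, in the quantitative form of Cheeger and Naber \cite{CN}, with Theorem A(ii) as the $\epsilon$-regularity theorem. The difficulty is that, at a characteristic point, the energy escapes to the boundary of the light cone, and ordinary rescalings may converge to zero. We overcome this with three ingredients:\\
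- a lower bound on the energy at \emph{every} point of $\Gamma$ (Proposition \ref{propnd});\\
- rescalings combined with unbounded Lorentz transformations, which follow the energy, together with a weighted estimate showing that these transformations distort distances by less than any power of the scale (Lemma \ref{lemconc});\\
- a rigidity result for limits which are self-similar about several points (Proposition \ref{proprig}).

\medskip

The paper is organized as follows:\\
- Section \ref{secw} recalls some known results and proves the lower bound.\\
- Section \ref{sech} sets up a Lorentz invariant framework and states the rigidity result.\\
- Sections \ref{secsize} and \ref{seccrit} assume that result and prove the theorems.\\
- Section \ref{secrig} proves the rigidity result.\\
Two appendices contain the energy computations and some facts on stationary solutions.

\section{Behavior of solutions in similarity variables}\label{secw}

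\subsection{Known results}

\begin{prop}[Non-characteristic points; see \cite{MZ05} for (i), and \cite{MZ16} for (ii) and (iii)]\label{propknown}
There is $\epsilon_0=\epsilon_0(N,p)>0$ such that, for every $x\in\RR$:\\
(i) $(w_x(s),\ps w_x(s))$ stays bounded in $H^1\times L^2(|y|<1)$ as $s\to\infty$;\\
(ii) $\|(w_x(s),\ps w_x(s))\|_\cH\ge\epsilon_0$ for all $s\ge-\log T(x)$;\\
(iii) if $\|(w_x(s),\ps w_x(s))\mp(\kappa(d),0)\|_\cH\le\epsilon_0$ for some $s$ and some $|d|<1$, then $x\in\RR_0$.
\end{prop}

We also use \cite[Proposition 1]{MZ07}: when $N=1$, the only stationary solutions of \eqref{eqw} with $A<\infty$ are $0$ and $\pm\kappa(d)$.

Uniqueness for \eqref{equ} holds in a Lorentz invariant class. Namely, two weak solutions which are $H^1$ in $(x,t)$ on a truncated backward light cone, with the same data on its base, coincide. Indeed, they belong to $L^q$ with $q=\frac{2(N+1)}{N-1}$, so that $|u|^{p-1}\in L^{(N+1)/2}$ by \eqref{condp}. One then applies the Strichartz estimate $L^{q'}\to L^q$ to their difference on short time intervals, as in \cite[Section 2]{KSV}.

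\subsection{Energy estimates}

Let $X=(x_0,T_0)$ with $0<T_0\le T(x_0)$. We say that $X$ is \emph{accessible} if its closed backward light cone meets $\Gamma$ at most at $X$. This is the case if $X\in D$ or $x_0\in\RR$. We write $E_X(s)$, $A(s)$, $P(s)$ for the functionals evaluated at $w_X(s)$, and
\[
Z(s)=\int(\ps w_X)^2\frac\rho{1-|y|^2}\,dy .
\]
If $X$ is accessible and $s>-\log T_0$, the closed section of the cone is a compact subset of $D$. Hence $w_Y(s)$, $\ps w_Y(s)$ and $E_Y(s)$ depend continuously on $Y$ at $Y=X$.

\begin{lem}[Energy estimates]\label{lemen}
Let $X$ be accessible and $s\ge s_X:=-\log T_0$.\\
(i) $E_X'=-2\alpha Z$ and $E_X\ge0$.\\
(ii) For $0<a<b$,
\[
\int_{s+a}^{s+b}(A+P)\le C_{a,b}E_X(s),\qquad E_X(s+3)\le C\int_s^{s+3}(P+Z).
\]
(iii) There is $C_0=C_0(N,p)$ such that, for all small $\gamma>0$,
\[
\int_{s_X}^\infty e^{-C_0\gamma^2(s-s_X)}\int w_X^2(1-|y|^2)^{\alpha-\gamma-1}dy\,ds\le C_\gamma ,
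\]
where $C_\gamma$ depends only on $\gamma$, $N$, $p$ and a bound for $(w_X,\ps w_X)(s_X)$ in $H^1\times L^2(|y|<1)$.
\end{lem}

Items (i) and (ii) are essentially in \cite{AM,MZ03}. The idea of perturbing the weight appears in Hamza and Zaag \cite{HZ}; the point of (iii) is that the rate is quadratic in $\gamma$. The proof is in Appendix \ref{appen}.

\subsection{Non-degeneracy at every blow-up point}

For $(x,t)$ in the backward light cone of $X$, let $\tau_X=\sqrt{(T_0-t)^2-|x-x_0|^2}$. A change of variables gives
\begin{equation}\label{Ptau}
\int_a^bP(s)\,ds=\iint_{e^{-b}<T_0-t<e^{-a},\ |x-x_0|<T_0-t}|u|^{p+1}\tau_X^{2\alpha}\,dx\,dt .
\end{equation}

\begin{prop}[Non-degeneracy]\label{propnd}
Every $X\in\Gamma$ is accessible, and
\[
\Theta(X):=\lim_{s\to\infty}E_X(s)\ge c_0(N,p)>0 .
\]
Moreover, $|u|^{p+1}$ is not integrable near the vertex of the backward light cone of $X$.
\end{prop}

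The first assertion is Theorem \ref{th1}(i).

\begin{proof}
{\bf Step 1: Accessible points.} If $x_0\in\RR$, Proposition \ref{propknown}(ii) and Lemma \ref{lemen} give $\epsilon_0^2\le\int_{s+1}^{s+2}(A+Z)\le CE_X(s)$. Thus $E_X\ge c_0$.

Now let $X=(x_0,T(x_0))$ be any accessible point of $\Gamma$. We slide cones from below, as in \cite{MZ08}. For $\delta\in(\frac12,1)$, let $x_\delta$ minimize $T(x)+\delta|x-x_0|$. By the triangle inequality, $T(x)\ge T(x_\delta)-\delta|x-x_\delta|$, so $x_\delta\in\RR$. The $x_\delta$ are bounded, and any limit point $x_*$ as $\delta\to1$ satisfies $T(x_*)+|x_*-x_0|\le T(x_0)$. Since $X$ is accessible, $x_*=x_0$. By continuity, $E_X\ge c_0$. As $\int^\infty Z<\infty$, Lemma \ref{lemen}(ii) yields
\begin{equation}\label{Pinf}
\int^\infty P(s)\,ds=\infty .
\end{equation}

{\bf Step 2: All points are accessible.} Suppose that $X\in\Gamma$ is not. Let $X_1=(x_1,t_1)$ be a lowest point of $\Gamma$ in the closed backward cone of $X$. Then $X_1$ is accessible and $0<t_1<T(x_0)$. Let $\Omega$ be the part of the open backward cone of $X_1$ where $t>t_1/2$.

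Apply Lemma \ref{lemen}(ii) to the points $X-(0,1/k)\in D$ and let $k\to\infty$. By \eqref{Ptau} and Fatou's lemma, $\iint_\Omega|u|^{p+1}\tau_X^{2\alpha}<\infty$. But $\tau_X\ge\tau_{X_1}$ in $\Omega$, and this contradicts \eqref{Pinf} for $X_1$.

The last assertion follows from \eqref{Ptau} and \eqref{Pinf}.
\end{proof}

\section{A Lorentz invariant formulation}\label{sech}

\subsection{Hyperbolic variables}

We use the classical foliation of the cone $\CC=\{(x,t)\mid t<-|x|\}$ by hyperboloids. Write $\xi\in\CC$ as $\xi=-\tau z$, where $\tau=e^{-\sigma}>0$ and $z$ belongs to the hyperbolic space $\HH=\{t=\sqrt{1+|x|^2}\}$. Let $z_t$ be the time component of $z$, and let $\ee=(0,1)\in\HH$.

Let $M$ be the cone $\CC$ with the Riemannian metric $d\sigma^2+g_\HH$ and the volume $d\mu=d\sigma\,dz$. The maps $\lambda\Lambda$, with $\lambda>0$ and $\Lambda\in SO^+(N,1)$, act transitively on $M$ by isometries. If $\xi=e^{-s}(y,-1)$, then
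\[
z_t=(1-|y|^2)^{-1/2},\qquad s=\sigma-\log z_t,\qquad dz=z_t^{N+1}dy .
\]
In particular, $s$ is $\sqrt2$-Lipschitz on $M$.

We identify a function $W(y)$ with the function $Q=z_t^{-\beta}W$ on $\HH$. Then
\[
A(W)=\int_\HH\Big(|\nabla Q|^2+\Big(\alpha^2-\frac{(N-1)^2}4\Big)Q^2\Big)dz,\qquad P(W)=\int_\HH|Q|^{p+1}dz .
\]
Since $-\Delta_\HH\ge\frac{(N-1)^2}4$, the form $A$ is equivalent to $\|Q\|_{H^1(\HH)}^2$. Stationary solutions of \eqref{eqw} with $A<\infty$ are the critical points in $H^1(\HH)$ of
\[
\EE=\tfrac12A-\tfrac1{p+1}P ,
\]
and they correspond to homogeneous solutions $U=\tau^{-\beta}Q(z)$ of the wave equation in $\CC$. The solitons become the functions $\kappa_0(\cosh\dist(\cdot,z_0))^{-\beta}$, with $z_0\in\HH$.

For $X\in\Gamma$, set $v_X(\xi)=\tau^\beta u(X+\xi)=z_t^{-\beta}w_X$. For any $w$, with $v=z_t^{-\beta}w$ and $S=\{a<s<b\}\subset M$, we have
\begin{equation}\label{dico}
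\int_S|v|^{p+1}d\mu=\int_a^bP,\qquad\int_S(\partial_\sigma v)^2d\mu=\int_a^bZ,\qquad\|v\|_{H^1(S)}^2\simeq\int_a^b(A+Z).
\end{equation}

Since $p+1<\frac{2(N+1)}{N-1}$, the Gagliardo--Nirenberg inequality holds on the unit balls $B_M(\xi,1)$ of $M$. Summing it over a covering with bounded overlap, as in \cite{Li}, we find $\theta\in(0,p-1]$ such that
\begin{equation}\label{lions}
\int_S|f|^{p+1}d\mu\le C\sup_{\xi\in S}\|f\|_{L^2(B_M(\xi,1))}^\theta\,\|f\|_{H^1(S^+)}^{p+1-\theta}.
\end{equation}
Here $S\subset M$ is arbitrary and $S^+$ is its $1$-neighborhood.

\subsection{Frames and compactness}

Fix a ball $\mathcal O\subset\R^N$, and let $\Gamma_0$ be the part of $\Gamma$ above it. From now on, constants may depend on $u$ and $\mathcal O$. By Section \ref{secw}, there are $K$ and an integer $s_0\ge1$ such that
\begin{equation}\label{K}
c_0\le E_X(s)\le K,\qquad\int_s^{s+1}(A+P+Z)\le K\qquad\mbox{for all }X\in\Gamma_0,\ s\ge s_0 .
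\end{equation}
Given $L\ge s_0$, we say that $X\in\Gamma_0$ is \emph{$L$-steady at height $h$} if
\[
h\le e^{-2L}\quad\mbox{and}\quad E_X(|\log h|-L)-E_X(|\log h|+L)\le1/L .
\]
This property becomes stronger as $L$ increases.

A \emph{frame} based at $X\in\Gamma_0$ is a map $g(\xi)=X+\lambda\Lambda\xi$. The function $u_g=\lambda^\beta u\circ g$ solves the wave equation, and $\tau^\beta u_g(\xi)=v_X(\lambda\Lambda\xi)$. The \emph{height} and the \emph{mass} of $g$ are
\[
h(g)=\lambda\|\Lambda\|,\qquad m(g)=\|\tau^\beta u_g\|_{L^2(B_M(-\ee,1))}=\|v_X\|_{L^2(B_M(-\lambda\Lambda\ee,1))},
\]
where $\|\Lambda\|$ is the Euclidean operator norm. Recall that $\|\Lambda^{-1}\|=\|\Lambda\|$ and $(\Lambda\ee)_t\le\|\Lambda\|\le2(\Lambda\ee)_t$. Writing $B_1$ for the closed Euclidean unit ball of $\R^{N+1}$, we get
\begin{equation}\label{tube}
\bar B\big(X,h(g)\|\Lambda\|^{-2}\big)\subset g(B_1)\subset\bar B(X,h(g)).
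\end{equation}
Also, for each compact set $G\subset\CC$,
\begin{equation}\label{slab}
|s(\lambda\Lambda\xi)+\log h(g)|\le C_G\quad\mbox{for }\xi\in G .
\end{equation}
The constant $C_G$ does not depend on $\Lambda$. This is what allows unbounded Lorentz transformations in the next lemma.

\begin{lem}[Compactness]\label{lemcomp}
Let $g_n$ be frames whose bases are $L_n$-steady at height $h(g_n)$, with $L_n\to\infty$. Along a subsequence, $u_{g_n}\to U=\tau^{-\beta}Q(z)$ strongly in $H^1_\loc(\CC)$, where $Q$ is a critical point of $\EE$ and $\|Q\|_{H^1(\HH)}^2\le CK$.
\end{lem}

\begin{proof}
By \eqref{dico}, \eqref{K} and \eqref{slab}, $u_{g_n}$ is bounded in $H^1_\loc(\CC)$, and $\xi\cdot\nabla_{x,t}u_{g_n}+\beta u_{g_n}\to0$ in $L^2_\loc$. A subsequence converges weakly in $H^1_\loc$, and strongly in $L^{p+1}_\loc$, to a solution $U$ which is homogeneous of degree $-\beta$.

Let $f_n=u_{g_n}-U$ and $0\le\chi\in C_c^\infty(\CC)$. Testing the equation of $f_n$ against $\chi f_n$ gives
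\[
\int\chi\big(|\nabla_xf_n|^2-(\partial_tf_n)^2\big)\to0 .
\]
Moreover, $\xi\cdot\nabla_{x,t}f_n\to0$ in $L^2_\loc$. Since $\xi$ is timelike, the form $|\nabla_xf|^2-(\partial_tf)^2+2\tau^{-2}(\xi\cdot\nabla_{x,t}f)^2$ is positive definite. So the convergence is strong in $H^1_\loc$.

Finally, let $G\subset\HH$ be compact. The sets $\{\xi\mid z\in G,\ 0<s(\lambda_n\Lambda_n\xi)+\log h(g_n)<1\}$ stay in a fixed compact subset of $M$, and their fibres over $G$ have length $1$. Hence \eqref{K} gives $\|Q\|_{H^1(G)}^2\le CK$, with $C$ independent of $G$.
\end{proof}

\begin{lem}[Concentrated frames]\label{lemconc}
There are constants $m_0>0$, $L_0$ and $R$ with the following properties, where a frame is called \emph{concentrated} if $m(g)\ge m_0$.\\
(i) If $X$ is $L_0$-steady at height $h$, it is the base of a concentrated frame with $e^{-3}h\le h(g)\le2h$.\\
(ii) If the base of $g$ is $R$-steady at height $h(g)$ and $m(g)\ge m_0/2$, then $g\circ\Lambda'$ is concentrated for some $\Lambda'$ with $\|\Lambda'\|\le R$.\\
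(iii) For each $\epsilon>0$, concentrated frames with $h(g)\le e^{-L_0}$ satisfy $\|\Lambda\|\le C_\epsilon h(g)^{-\epsilon}$.
\end{lem}

\begin{proof}
(i) Let $S=\{0<s+\log h<3\}$. If $L_0$ is large, Lemma \ref{lemen}(ii), \eqref{dico} and \eqref{K} give $\int_S|v_X|^{p+1}d\mu\ge c$ and $\|v_X\|_{H^1(S^+)}\le C$. By \eqref{lions}, there is a unit ball centred in $S$ on which the $L^2$ norm of $v_X$ is at least some constant $m_1>0$. Writing its centre as $-\lambda\Lambda\ee$, we obtain (i) for any $m_0\le m_1$.

(ii) Let $Q\ne0$ be a critical point of $\EE$ with $\|Q\|_{H^1}^2\le CK$. Let $m$ be the supremum of its $L^2$ norms on unit balls of $M$. Since $A(Q)=P(Q)$, \eqref{lions} gives
\[
\|Q\|_{H^1}^2\le Cm^\theta\|Q\|_{H^1}^{p+1-\theta},\qquad\mbox{where }p+1-\theta\ge2 .
\]
Hence $m\ge m_2$ for some constant $m_2>0$. Fix $m_0=\min(m_1,m_2/2)$.

If (ii) failed for $R=R_n\to\infty$, with frames $g_n$, Lemma \ref{lemcomp} would give a limit $Q\ne0$. As $Q$ does not depend on $\sigma$, there would be a fixed $\Lambda'$ with $\lim m(g_n\circ\Lambda')>m_0$. This is a contradiction.

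(iii) On $B_M(-\lambda\Lambda\ee,1)$ we have $z_t\ge c\|\Lambda\|$ and $|s+\log h(g)|\le C$. Since
\[
v_X^2z_t^{2\gamma}d\mu=w_X^2(1-|y|^2)^{\alpha-\gamma-1}dy\,ds ,
\]
Lemma \ref{lemen}(iii) yields $m_0^2\|\Lambda\|^{2\gamma}\le C_\gamma h(g)^{-C_0\gamma^2}$. It remains to take $\gamma$ small.
\end{proof}

\subsection{Statement of the rigidity result}

\begin{prop}[Rigidity]\label{proprig}
Let $g_n$ be frames, and let $F_n\subset\Gamma_0\cap g_n(B_1)$ contain the base of $g_n$. Assume that all points of $F_n$ are $L_n$-steady at height $h(g_n)$, with $L_n\to\infty$. Assume also that $u_{g_n}\to U\not\equiv0$ in $H^1_\loc(\CC)$, and that $g_n^{-1}(F_n)$ converges in Hausdorff distance to a compact set $F$. Let $V$ be the linear span of $F$.\\
(i) The space $V$ is spacelike. For any $\eta_n\in g_n^{-1}(F_n)$, we have $u_{g_n}(\eta_n+\cdot)\to U$ in $H^1_\loc(\CC)$.\\
(ii) If $\dim V\ge N-1$, the profile of $U$ is $\pm\kappa(d)$ for some $|d|<1$.\\
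(iii) If $\dim V=N$ and $\eta_n\in g_n^{-1}(F_n)$ tends to an interior point, relative to $V$, of the convex hull of $F$, then $g_n(\eta_n)$ is regular for infinitely many $n$.
\end{prop}

The proof is postponed to Section \ref{secrig}.

\section{Size of the singular set}\label{secsize}

In this section, we assume Proposition \ref{proprig} and prove Theorem \ref{th1}, Corollary \ref{cor} and Theorem \ref{th2}.

\subsection{Proof of Theorem \ref{th1} and Corollary \ref{cor}}

Item (i) of the theorem is contained in Proposition \ref{propnd}. We prove item (ii) in three steps.

\medskip

{\bf Step 1: From one scale to the next.}

\begin{lem}[One step of the covering]\label{lemstep}
There is $C_1$ such that, for every $\delta\in(0,1)$, the following holds for $L$ large enough. Let $g$ be a concentrated frame. Let $F'\subset\Gamma_0\cap g(B_1)$ be a set of singular points which contains the base of $g$, all of them $L$-steady at height $h(g)$. Then $F'$ is covered by at most $C_1\delta^{1-N}$ sets $g_i(B_1)$, where the $g_i$ are concentrated frames based in $F'$, with $h(g_i)\le R\delta\,h(g)$.
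\end{lem}

\begin{proof}
We claim that, for $L$ large:\\
(a) $g^{-1}(F')$ is covered by $C_N(R/\delta)^{N-1}$ balls $\bar B(\eta_i,\delta/R)$ with $\eta_i\in g^{-1}(F')$;\\
(b) for every $\eta\in g^{-1}(F')$, the frame $\xi\mapsto g(\eta+\delta\xi)$ has mass at least $m_0/2$.

Otherwise, take counterexamples $(g_n,F_n)$ with $L_n\to\infty$. Along a subsequence, Proposition \ref{proprig} applies, and $U\not\equiv0$ because $g_n$ is concentrated. By item (i) of that proposition and the homogeneity of $U$, the masses in (b) tend to $\lim m(g_n)\ge m_0$. So (b) holds for $n$ large.

If $\dim V\le N-1$, the set $F$ lies in a unit ball of dimension $N-1$. If $\dim V=N$, then by item (iii) it lies on the boundary of its convex hull in $V$. That boundary is the image of the sphere of radius $2$ in $V$ under the nearest point projection, which is $1$-Lipschitz. In both cases, $F$ is covered by $C_N(R/\delta)^{N-1}$ balls of radius $\delta/(4R)$. So (a) holds for $n$ large, and the claim is proved.

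If $L\ge R+|\log\delta|$, the points of $F'$ are $R$-steady at height $\delta h(g)$. By (b) and Lemma \ref{lemconc}(ii), there are concentrated frames $g_i(\xi)=g(\eta_i+\delta\Lambda_i\xi)$ with $\|\Lambda_i\|\le R$. They satisfy $h(g_i)\le R\delta\,h(g)$ and $g_i(B_1)\supset g(\bar B(\eta_i,\delta/R))$. We conclude by (a).
\end{proof}

{\bf Step 2: Intervals of scales with a small energy drop.}

Fix $\epsilon\in(0,1)$. Choose $\delta<1/R$ so small that $C_1\delta^{1-N}\le(R\delta)^{1-N-\epsilon}$. Then fix $L\ge L_0$ as in Lemma \ref{lemstep}.

\begin{lem}[Covering across many scales]\label{lemint}
Let $\epsilon'>0$, and let $s_0\le a\le b$. Let $F'\subset\Gamma_0$ be a set of singular points, of diameter at most $2e^{-a}$, on which $E_X(a)-E_X(b)\le1/L$. Then $F'$ is covered by $Ce^{\epsilon'a}e^{(N-1+\epsilon)(b-a)}$ balls of radius $e^{-b}$, where $C$ does not depend on $a$, $b$ or $F'$.
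\end{lem}

\begin{proof}
We may assume that $b-a>3L+4$. The points of $F'$ are $L$-steady at all heights $h$ with $a+2L\le|\log h|\le b-L$. By Lemma \ref{lemconc}(i), each $X\in F'$ is the base of a concentrated frame $g_X$ with
\[
a+2L\le|\log h(g_X)|\le a+2L+4 .
\]
By \eqref{tube} and Lemma \ref{lemconc}(iii), $g_X(B_1)$ contains the ball of centre $X$ and radius $ce^{-a-\epsilon'a/(N+1)}$. Hence $Ce^{\epsilon'a}$ of the sets $g_X(B_1)$ cover $F'$.

Apply Lemma \ref{lemstep} to each $F'\cap g_X(B_1)$. Repeat this on each new frame as long as its height is at least $e^{L-b}$. Each generation multiplies the height by at most $R\delta$, so there are at most $1+(b-a)/|\log(R\delta)|$ generations. By the choice of $\delta$, each initial frame produces at most $Ce^{(N-1+\epsilon)(b-a)}$ final frames. By \eqref{tube}, each final set $g(B_1)$ is covered by $C$ balls of radius $e^{-b}$.
\end{proof}

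{\bf Step 3: Conclusion.}

Let $n\ge s_0$ be an integer and let $X\in\Gamma_0$ be singular. Put $a_1=s_0$. Let $b_j$ be the largest integer in $[a_j,n]$ with $E_X(a_j)-E_X(b_j)\le1/L$. If $b_j<n$, put $a_{j+1}=b_j+1$ and continue.

The energy drops by more than $1/L$ between $a_j$ and $a_{j+1}$. By \eqref{K}, there are at most $J=KL+1$ intervals $[a_j,b_j]$. Hence at most $(n+1)^J$ different sequences of intervals occur as $X$ varies.

Consider the points with a given sequence. Apply Lemma \ref{lemint} with $\epsilon'=\epsilon/J$ to each interval in turn, passing from radius $e^{-b_j}$ to radius $e^{-a_{j+1}}$ at the cost of a constant factor. These points are covered by $Ce^{(N-1+2\epsilon)n}$ balls of radius $e^{-n}$. Summing over the sequences and projecting to $\R^N$, we cover $\Sigma\cap\mathcal O$ by $Ce^{(N-1+3\epsilon)n}$ balls of radius $e^{-n}$. Since $\epsilon$ is arbitrary, this proves item (ii). The last sentence of Theorem \ref{th1} follows from Theorem A(i).\qed

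\begin{proof}[Proof of Corollary \ref{cor}]
Openness is Theorem A(ii). Given blow-up data, Theorem \ref{th1} provides $x_n\in\RR_0$ with $x_n\to x_0$. The point $x_0$ is regular for $u(\cdot+x_n-x_0,t)$, and the data of this solution tend to those of $u$ in $H^1\times L^2$.
\end{proof}

\subsection{Proof of Theorem \ref{th2}}

The example is given in Appendix \ref{appstat}. To prove the upper bound, fix $\delta\in(0,\frac14)$, and let $\Sigma'$ be the part of $\Gamma_0$ above $\RR\setminus\RR_0$.

\medskip

{\bf Step 1: Flatness.} We claim that each $X\in\Sigma'$ has a number $L(X)$ with the following property. For every $r\le e^{-2L(X)}$, the points of $\Gamma_0\cap\bar B(X,r)$ which are $L(X)$-steady at height $r$ lie within distance $\delta r$ of an affine plane of dimension $N-2$ through $X$.

Suppose not. We then have $r_n\to0$, frames $g_n(\xi)=X+r_n\xi$, and sets $F_n\subset g_n(B_1)$ of points which are $L_n$-steady at height $r_n$, with $L_n\to\infty$, violating the conclusion. Since $E_X(s)$ converges, we may add $X$ to $F_n$, after replacing $L_n$ by a smaller sequence tending to infinity. Along a subsequence, $u_{g_n}\to U$, with some profile $W$, and $g_n^{-1}(F_n)\to F$, where $F$ spans a space of dimension at least $N-1$.

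The convergence in $H^1_\loc(\CC)$, Proposition \ref{propknown}(i) and the vanishing of $\rho$ at $|y|=1$ give
\[
\int_0^1\|(w_X,\ps w_X)(s+|\log r_n|)-(W,0)\|_\cH^2\,ds\to0 .
\]
By Proposition \ref{propknown}(ii), $W\ne0$. By Proposition \ref{proprig}(ii), $W=\pm\kappa(d)$. By Proposition \ref{propknown}(iii), $X$ is regular, which is a contradiction.

\medskip

{\bf Step 2: Covering.} The set $\Sigma'$ is the union, over large integers $j$ and $k$, of the sets
\[
\Sigma_{j,k}=\{X\in\Sigma'\mid L(X)\le j,\ E_X(k)-\Theta(X)\le1/j\}.
\]
For $r\le e^{-2j-k}$, all points of $\Sigma_{j,k}$ are $j$-steady at height $r$. By Step 1, for each $X\in\Sigma_{j,k}$, the set $\Sigma_{j,k}\cap\bar B(X,r)$ is covered by $C_N\delta^{2-N}$ balls of radius $4\delta r$ centred in $\Sigma_{j,k}$. Iterating, we see that $\Sigma_{j,k}$, and hence $\Sigma'$, has Hausdorff dimension at most
\[
\frac{\log(C_N\delta^{2-N})}{|\log(4\delta)|}.
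\]
This tends to $N-2$ as $\delta\to0$.

If $N=2$, Step 1 gives $\Sigma_{j,k}\cap\bar B(X,r)\subset\bar B(X,\delta r)$ for all small $r$. So $\Sigma_{j,k}$ consists of isolated points, and $\Sigma'$ is countable.\qed

\section{Two criteria for regularity}\label{seccrit}

We prove Theorem \ref{th3} here, again assuming Proposition \ref{proprig}. Fix $X=(x_0,T(x_0))$ with $x_0$ in the interior of $\mathcal O$. We view $v=v_X$ as a function of $(s,z)$.

\subsection{Decomposition into stationary solutions}

The following lemma is proved in Appendix \ref{appstat}.

\begin{lem}[Stationary solutions]\label{lemstat}
Let $Q\ne0$ be a critical point of $\EE$. If $Q$ changes sign, then $\EE(Q)\ge2E_*$. Otherwise $Q=\pm\kappa(d)$ for some $|d|<1$, and the kernel of $\EE''(Q)$ is spanned by the derivatives of $\kappa(d)$ with respect to $d$.
\end{lem}

Fix $\zeta\in C_c^\infty(0,3)$ with $\int\zeta^2=1$. Put $\zeta_s=\zeta(\cdot-s)$ and
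\[
\bar v_s=\int\zeta_s^2(s')v(s')\,ds'\in H^1(\HH),\qquad Z_s=\int_s^{s+3}Z=\frac{E_X(s)-E_X(s+3)}{2\alpha}.
\]

\begin{lem}[Time averages are almost stationary]\label{lemavg}
For $s\ge s_0$, the function $\bar v_s$ is bounded in $H^1(\HH)$, and
\[
\|\EE'(\bar v_s)\|_{H^{-1}}^2+\Big|\int\zeta_s^2E_X-\EE(\bar v_s)\Big|\le CZ_s .
\]
\end{lem}

\begin{proof}
Let $S=\{s<s'<s+3\}$ and $f=v-\bar v_s$. By \eqref{K}, $v$ and $\bar v_s$ are bounded in $H^1(S)$ and $L^{p+1}(S)$. By Poincar\'e's inequality in $s'$, we have $\|f\|_{L^2(S)}^2+\|\ps f\|_{L^2(S)}^2\le CZ_s$.

Test \eqref{eqw} against a function and integrate by parts in the terms $\ps^2w$ and $y\cdot\nabla\ps w$. Using \eqref{dico}, we obtain
\begin{equation}\label{weak}
\Big|\int\EE'(v)\varphi\,ds'\Big|\le CZ_s^{1/2}\|\varphi\|_{H^1(M)}\quad\mbox{for $\varphi$ supported in $S$.}
\end{equation}
By H\"older's inequality and \eqref{lions}, for every $\delta>0$,
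\[
\mathcal N:=\int_S\zeta_s^2(|v|+|\bar v_s|)^{p-1}f^2d\mu\le C\|\zeta_sf\|_{L^{p+1}}^2\le\delta\|\zeta_sf\|_{H^1}^2+C_\delta Z_s .
\]
Take $\varphi=\zeta_s^2f$ in \eqref{weak}. Since $\int\zeta_s^2f\,ds'=0$, we have $\int\EE'(\bar v_s)\varphi\,ds'=0$. Subtracting,
\[
\|\zeta_sf\|_{H^1}^2\le C\int\zeta_s^2A(f)\,ds'+CZ_s\le CZ_s^{1/2}\|\zeta_sf\|_{H^1}+C\mathcal N+CZ_s .
\]
Hence $\|\zeta_sf\|_{H^1}^2+\mathcal N\le CZ_s$.

Expand $\EE(v)$ about $\bar v_s$. The linear term has zero average, so $\int\zeta_s^2\EE(v)\,ds'=\EE(\bar v_s)+O(Z_s)$. Since $E_X=\EE(v)+O(Z)$, the estimate on the energy follows. Finally, for $\psi\in H^1(\HH)$,
\[
\EE'(\bar v_s)\psi=\int\zeta_s^2\EE'(v)\psi\,ds'+O\big(\|\zeta_sf\|_{L^{p+1}}\|\psi\|_{H^1}\big),
\]
and we conclude by \eqref{weak}.
\end{proof}

Thus, for any $s_n\to\infty$, the sequence $\bar v_{s_n}$ is a Palais--Smale sequence for $\EE$ at the level $\Theta(X)>0$. We apply the concentration-compactness decomposition of such sequences (\cite{Li}; see \cite{BS} for hyperbolic space, and \cite{Fei} for its use with damped waves). Along a subsequence,
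\begin{equation}\label{dec}
\bar v_{s_n}=\sum_{j=1}^kQ^j\circ(\Lambda_n^j)^{-1}+o(1)\ \mbox{ in }H^1(\HH),\qquad\Theta(X)=\sum_{j=1}^k\EE(Q^j).
\end{equation}
Here $k\ge1$, the $Q^j$ are non-zero critical points of $\EE$, and $\dist(\Lambda_n^i\ee,\Lambda_n^j\ee)\to\infty$ for $i\ne j$. By Lemma \ref{lemstat}, at every point of $\Gamma$,
\begin{equation}\label{gap}
\Theta=E_*\quad\mbox{or}\quad\Theta\ge2E_* .
\end{equation}

\subsection{Proof of Theorem \ref{th3}}

{\bf Step 1: The energy criterion.} In case (i), \eqref{gap} gives $\Theta(X)=E_*$. We show that this forces $X$ to be regular.

Let $L_n\to\infty$. By continuity, there are times $s_n$ and neighborhoods $\mathcal U_n$ of $X$ in $\Gamma$ such that $E_Y(s_n)\le E_*+1/L_n$ for $Y\in\mathcal U_n$. Since $E_Y\ge E_*$ by \eqref{gap}, all points of $\mathcal U_n$ are $L_n$-steady at all heights below $e^{-s_n-2L_n}$. By Lemma \ref{lemconc}(i), we can choose concentrated frames $g_n$ based at $X$, with heights below this value, such that $F_n=\Gamma\cap g_n(B_1)\subset\mathcal U_n$. Along a subsequence, Proposition \ref{proprig} applies.

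For $|x|\le\frac12$, the segment from $(x,-|x|)$ to $(x,|x|)$ joins the causal past of the origin to its causal future, so it meets $g_n^{-1}(F_n)$. Hence $F$ has a point above every such $x$. As $V$ is spacelike, it has dimension $N$, and $F$ contains a neighborhood of $0$ in $V$. Proposition \ref{proprig}(iii), with $\eta_n=0$, shows that $X$ is regular.

\medskip

{\bf Step 2: An inequality near sums of positive solitons.} In case (ii), we may assume that $u$ is bounded from below. Then $\bar v_s\ge-Ce^{-\beta s}$, so all the $Q^j$ in \eqref{dec} are nonnegative. By Lemma \ref{lemstat}, they are solitons, and $\Theta(X)=kE_*$. By Step 1, it is enough to rule out $k\ge2$. The mechanism is that solitons of the same sign attract each other, as for the damped Klein--Gordon equation in $\R^N$ \cite{CMYZ,CD}.

Assume that $k\ge2$. We claim that, for $s$ large,
\begin{equation}\label{loj}
\EE(\bar v_s)\le\Theta(X)+C\|\EE'(\bar v_s)\|_{H^{-1}}^2 .
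\end{equation}
It suffices to prove this along a sequence satisfying \eqref{dec}. We drop the index $n$.

Let $Q_j=\kappa_0(\cosh\dist(\cdot,z_j))^{-\beta}$ and $\Phi=\sum_jQ_j$. Choose the centres $z_j$, near those given by \eqref{dec}, so as to minimize $A(q)$, where $q=\bar v_s-\Phi$. Then $q\to0$ in $H^1$, and by Lemma \ref{lemstat}, $q$ is $A$-orthogonal to the kernel of each $\EE''(Q_j)$.

These conditions imply $\|q\|_{H^1}\le C\|\EE''(\Phi)q\|_{H^{-1}}$. Otherwise, we would have functions $\tilde q$ satisfying them, with $A(\tilde q)=1$ and $\EE''(\Phi)\tilde q\to0$. Their weak limit around each centre would lie in the kernel and be orthogonal to it, hence vanish. Then $\int\Phi^{p-1}\tilde q^2\to0$ and $A(\tilde q)\to0$, which is absurd.

Since $\EE'(\bar v_s)=\EE'(\Phi)+\EE''(\Phi)q+o(\|q\|_{H^1})$, we get $\|q\|_{H^1}\le C\|\EE'(\bar v_s)\|_{H^{-1}}+C\|\EE'(\Phi)\|_{H^{-1}}$. Taylor's formula then gives
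\begin{equation}\label{tay}
\EE(\bar v_s)\le\EE(\Phi)+C\|\EE'(\Phi)\|_{H^{-1}}^2+C\|\EE'(\bar v_s)\|_{H^{-1}}^2 .
\end{equation}

Let $\ell_{ij}=\dist(z_i,z_j)$ and $I=\sum_{i\ne j}\int Q_i^pQ_j$. Integrating over a unit ball about $z_i$, we see that $I\ge ce^{-\beta\ell_{ij}}$. Next, use Fermi coordinates $(\ell,\varrho)$ along the geodesic from $z_i$ to $z_j$. In these coordinates, $\cosh\dist(\cdot,z_i)=\cosh\varrho\cosh\ell$, and the volume density is $\cosh\varrho\sinh^{N-2}\varrho$. As $2\beta>N-1$, we find
\[
\int(Q_iQ_j)^\nu\le C(1+\ell_{ij})e^{-\nu\beta\ell_{ij}}=o(I)\quad\mbox{for every }\nu>1 .
\]
Singling out the largest of the $Q_j$ at each point, we also have
\begin{gather*}
\Big|\Phi^p-\sum_jQ_j^p\Big|\le C\sum_{i\ne j}(Q_iQ_j)^{\min(p,2)/2},\\
\Phi^{p+1}\ge\sum_jQ_j^{p+1}+(p+1)\sum_{i\ne j}Q_i^pQ_j-C\sum_{i\ne j}(Q_iQ_j)^{(p+1)/2}.
\end{gather*}
The first inequality gives $\|\EE'(\Phi)\|_{H^{-1}}^2=o(I)$. Since $A(\Phi)=\sum_jA(Q_j)+I$, the second gives $\EE(\Phi)\le kE_*-\frac12I+o(I)$. Now \eqref{loj} follows from \eqref{tay}.

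\medskip

{\bf Step 3: Conclusion.} By \eqref{loj} and Lemma \ref{lemavg}, for $s$ large,
\[
E_X(s+3)-\Theta(X)\le C\big(E_X(s)-E_X(s+3)\big).
\]
So $E_X(s)-\Theta(X)$ and $Z_s$ decay exponentially. Since $\|\frac d{ds}\bar v_s\|_{L^2(\HH)}\le CZ_s^{1/2}$, the function $\bar v_s$ converges in $L^2(\HH)$. This contradicts \eqref{dec} with $k\ge2$, in which at least one soliton escapes to infinity. Theorem \ref{th3} is proved.\qed

\section{Proof of the rigidity result}\label{secrig}

We first check that regularity can be tested in any frame.

\begin{lem}[Lorentz invariance of regular points]\label{lemlor}
Let $g$ be a frame and $B=B(y_*,r)$ a ball such that $g(\bar B\times\{t_0\})$ lies in the interior of $D$. Let $\tilde u$ be a solution with data in $H^1\times L^2$ at time $t_0$, equal to those of $u_g$ on $B$. Then $g^{-1}(\Gamma)$ coincides with the blow-up surface of $\tilde u$ in
\[
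\mathcal K=\{(x,t)\mid t>t_0,\ |x-y_*|<r-(t-t_0)\}.
\]
Moreover, if $\eta\in\mathcal K$ is regular for $\tilde u$, then $g(\eta)$ is regular for $u$.
\end{lem}

\begin{proof}
By uniqueness, $\tilde u=u_g$ on the part of $\mathcal K$ where both are defined. If the two domains differed in $\mathcal K$, a blow-up point of one solution would lie in the domain of the other. The common solution would then be in $L^{p+1}$ near the vertex of the backward cone of that point. This contradicts Proposition \ref{propnd}, applied to $u$ or to $\tilde u$.

Let $\eta$ be regular for $\tilde u$, and let $Y=g(\eta)$. A Lorentz transformation maps an open cone containing $\bar\CC\setminus\{0\}$ to another such cone. So $Y$ is non-characteristic.

Let $\tilde v$ be the function $v_\eta$ associated with $\tilde u$, and let $\tilde Q$ be its limit, which is a soliton up to sign. By \eqref{dico} and $\int^\infty Z<\infty$, the norm $\|\tilde v-\tilde Q\|_{H^1(a<s<a+1)}$ tends to $0$ as $a\to\infty$. Now $\tilde v=v_Y\circ(\lambda\Lambda)$, and the isometry $\lambda\Lambda$ changes $s$ by a bounded amount. So the same holds for $v_Y-\tilde Q\circ\Lambda^{-1}$. By \eqref{dico} again, $(w_Y,\ps w_Y)$ tends to some $\pm(\kappa(d),0)$ in $\cH$ along a sequence of times. Proposition \ref{propknown}(iii) shows that $Y$ is regular.
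\end{proof}

\begin{proof}[Proof of Proposition \ref{proprig}]
By Lemma \ref{lemcomp}, $U=\tau^{-\beta}Q$ with $Q\in H^1(\HH)$.

\medskip

{\bf Step 1: Translation invariance and item (i).} Let $\eta_n\in g_n^{-1}(F_n)$ tend to $\eta\in F$ along a subsequence. Apply Lemma \ref{lemcomp} to the frames $g_n(\eta_n+\cdot)$. Along a further subsequence, $u_{g_n}$ converges in $H^1_\loc(\eta+\CC)$ to a function $U_\eta$ which is homogeneous about $\eta$.

On $\CC\cap(\eta+\CC)$ we have $U_\eta=U$. Hence, on this set,
\[
\xi\cdot\nabla_{x,t}U+\beta U=0=(\xi-\eta)\cdot\nabla_{x,t}U+\beta U,
\]
so that $\eta\cdot\nabla_{x,t}U=0$. Every compact subset of $\CC$ has a dilate in $\eta+\CC$. By homogeneity, $\eta\cdot\nabla_{x,t}U=0$ in all of $\CC$.

It follows that $U_\eta(\eta+\xi)=U(\xi)$ when $\xi$ and $\eta+\xi$ are both in $\CC$. By homogeneity, this holds for all $\xi\in\CC$. The limit does not depend on the subsequence, which proves the convergence stated in (i). We have also shown that $U$ is invariant in $\CC$ along all directions of $V$.

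Suppose that $V$ contains a past-directed causal vector $\eta\ne0$. Take a ball $G$ with $\bar G\subset\CC$ and $\int_G|U|^{p+1}>0$. The sets $G+k\eta$, $k\ge1$, lie in $\CC$, the oscillation of $s$ on them is bounded, and $\inf_{G+k\eta}\tau\to\infty$. Therefore
\[
CP(Q)\ge\int_{G+k\eta}|U|^{p+1}\tau^{2\alpha}\,d\xi\ge\Big(\inf_{G+k\eta}\tau\Big)^{2\alpha}\int_G|U|^{p+1}\,d\xi\to\infty ,
\]
which is absurd. So $V$ is spacelike.

\medskip

{\bf Step 2: Item (ii).} After a fixed Lorentz transformation, $V$ contains $\{x_1=t=0\}$. The profile of $U$ is then a function $W(y_1)$, which is a stationary solution of \eqref{eqw} in dimension one. Integrating $\rho$ in $(y_2,\dots,y_N)$ gives a multiple of $(1-y_1^2)^\beta$, which is the one-dimensional weight. So $W$ has finite one-dimensional energy, and $W=\pm\kappa(d)$ by \cite[Proposition 1]{MZ07}. The family of solitons is Lorentz invariant, and (ii) follows.

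\medskip

{\bf Step 3: Item (iii).} Composing $g_n$ with a fixed Lorentz transformation, we may assume that $V=\{t=0\}$. Then $U=\pm\kappa_0(-t)^{-\beta}$. By Step 1, $u_{g_n}$ converges to this function in $H^1_\loc(\Omega)$, where $\Omega$ is the open set $F+\CC$.

Let $(y_*,0)\in F$ be the limit of $\eta_n$. It is interior to the convex hull of $F$. So there is $c>0$ such that, for every unit vector $\omega\in\R^N$, some $(y,0)\in F$ satisfies $\omega\cdot(y-y_*)\ge c$. For this $y$ and for $r$ large, independently of $\omega$,
\[
|y_*+r\omega-y|^2\le r^2-2cr+(\operatorname{diam}F)^2<r^2 .
\]
Thus $\Omega$ contains the sphere $\{|x-y_*|=r,\ t=-r\}$. It also contains the open ball bounded by this sphere, because $(y_*,0)\in F$. In other words, the convergence holds \emph{across} the backward light cone of $(y_*,0)$.

Since $\Omega$ is open, Fubini's theorem provides $\gamma>0$, a slightly different $r$ and a subsequence such that
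\[
(u_{g_n},\partial_tu_{g_n})(-r)\to(U,\partial_tU)(-r)\quad\mbox{in }H^1\times L^2(B(y_*,r+2\gamma)).
\]
Multiply these data by a cut-off function supported in this ball and equal to $1$ on $B(y_*,r+\gamma)$. Let $\tilde u_n$ and $\hat u$ be the solutions with the resulting data at time $-r$.

By finite speed of propagation, $\hat u=\pm\kappa_0(-t)^{-\beta}$ when $-r<t<0$ and $|x-y_*|<\gamma-t$. So $y_*$ is regular for $\hat u$. By Theorem A(ii), all points of a fixed ball about $y_*$ are regular for $\tilde u_n$ when $n$ is large.

For $n$ large, $\eta_n$ lies in the cone $\mathcal K$ with base $B(y_*,r+\gamma)\times\{-r\}$. By Lemma \ref{lemlor}, it lies on the blow-up surface of $\tilde u_n$, and $g_n(\eta_n)$ is regular for $u$.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lemen}}\label{appen}

Let $0\le\gamma\le\alpha/4$ and $\phi=(1-|y|^2)^{\alpha-\gamma}$. In this appendix, $A$, $P$, $Z$ and $E$ are computed with the weight $\phi$ instead of $\rho$, and $I=\int w\,\ps w\,\phi$. Integrating $\dv(yw^2\phi)$ gives Hardy's inequality, so that
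\begin{equation}\label{hardy}
\int\Big(\frac{w^2}{1-|y|^2}+(1-|y|^2)(y\cdot\nabla w)^2\Big)\phi\le CA .
\end{equation}
Note that
\[
\cL w=\phi^{-1}\dv(\phi\nabla w-\phi(y\cdot\nabla w)y)-2\gamma\,y\cdot\nabla w .
\]
Multiply \eqref{eqw} by $\ps w\,\phi$ and by $w\phi$. For accessible $X$, the solution is continuous with values in $H^1\times L^2(|y|<1)$, and the usual regularization justifies the identities
\begin{align*}
E'&=-2\int(\ps w)^2\frac{\alpha-\gamma|y|^2}{1-|y|^2}\phi-2\gamma\int\ps w\,(y\cdot\nabla w)\phi,\\
I'&=P-A+\int(\ps w)^2\phi-(2\beta+1)I+2\int\ps w\dv(yw\phi)-2\gamma\int w\,(y\cdot\nabla w)\phi .
\end{align*}
By \eqref{hardy} and the Cauchy--Schwarz inequality,
\begin{equation}\label{three}
E'\le-\alpha Z+C\gamma^2A,\qquad|I'+A-P|\le C(Z+\sqrt{AZ}+\gamma A),\qquad|I|\le C\sqrt{AZ}.
\end{equation}
If $X\in D$, then $(w,\ps w)\to0$ in $H^1\times L^2(|y|<1)$ as $s\to\infty$, by scaling and Sobolev's inequality, since $\alpha>0$. In that case $E$ and $I$ tend to $0$.

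\medskip

(i) Take $\gamma=0$. Then $E'=-2\alpha Z$. This gives $E\ge0$ for $X\in D$, and by continuity for all accessible $X$.

\medskip

(ii) Take $\gamma=0$. Let $\chi=\zeta^2(\cdot-s)$ with $\zeta\in C_c^\infty(0,\infty)$, and let $Z_\chi$ be the integral of $Z$ over the support of $\chi$. Since $|\chi'|\le C\sqrt\chi$, \eqref{three} gives, for every $\delta>0$,
\[
\Big|\int\chi(A-P)\Big|\le\delta\int\chi A+C_{\delta,\zeta}Z_\chi .
\]
Recall that $\frac12A-\frac1{p+1}P\le E\le\frac12(A+Z)$. Taking $\delta$ small, we deduce that
\[
\int\chi(A+P)\le C\int\chi E+CZ_\chi,\qquad\int\chi E\le C\int\chi P+CZ_\chi .
\]
Both estimates of (ii) follow, since $E$ is nonincreasing and $Z_\chi\le E(s)/(2\alpha)$.

\medskip

(iii) We have $P\ge\frac{p+1}2A-(p+1)E$. For $\gamma$ small, \eqref{three} therefore gives
\[
I'\ge\tfrac{p-1}4A-(p+1)E-CZ .
\]
Let $H=E-C_2\gamma^2I$ and $C_0=(p+1)C_2$. Then
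\[
H'\le-(\alpha-CC_2\gamma^2)Z-\Big(\tfrac{p-1}4C_2-C\Big)\gamma^2A+C_0\gamma^2H+C_0C_2\gamma^4I .
\]
Fixing $C_2$ large and then taking $\gamma$ small, we obtain $H'\le C_0\gamma^2H-\gamma^2A$. If $X\in D$, then $H\to0$, so that
\[
\gamma^2\int_{s_X}^\infty e^{-C_0\gamma^2(s-s_X)}A\,ds\le H(s_X).
\]
We conclude by \eqref{hardy}. For accessible $X\in\Gamma$, we apply this to $X-(0,1/k)$ and use Fatou's lemma.\qed

\section{Stationary solutions}\label{appstat}

\begin{lem}[Radial solutions]\label{lemrad}
Let $W(r)$, $r=|y|$, be a radial stationary solution of \eqref{eqw} with $A(W)<\infty$. Then $W$ extends to a $C^1$ solution on $[0,1+\epsilon)$ for some $\epsilon>0$. If $W>0$ in the unit ball, then $W=\kappa_0$.
\end{lem}

\begin{proof}
By elliptic regularity, $W$ is $C^2$ in the open ball. With $G(W)=\beta(\beta+1)W-|W|^{p-1}W$, the equation is
\[
\big(r^{N-1}(1-r^2)^{\alpha+1}W'\big)'=r^{N-1}(1-r^2)^\alpha G(W).
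\]
The right-hand side is integrable. So $(1-r^2)^{\alpha+1}W'$ has a limit at $r=1$, and this limit is $0$ because $A(W)<\infty$. Thus
\begin{equation}\label{volt}
W'(r)=\frac1{1-r^2}\int_1^r\Big(\frac\varrho r\Big)^{N-1}\Big(\frac{1-\varrho^2}{1-r^2}\Big)^\alpha G(W(\varrho))\,d\varrho .
\end{equation}
By the Cauchy--Schwarz inequality, $|W|\le C(1-r)^{-b}$ with $b=\alpha/2<\frac1{p-1}$. For $0\le b\le\alpha/2$, such a bound and \eqref{volt} give $|W'|\le C(1-r)^{-pb}$. Since $pb-1<b$, finitely many iterations show that $W$ and $W'$ are bounded.

Given $W(1)$, the contraction principle gives a unique solution of \eqref{volt} on both sides of $r=1$, and it is $C^1$. This provides the extension. It also shows that $W(1)\ne0$ unless $W\equiv0$.

Assume now that $W>0$. We use Obata's identity \cite{O} in the real dimension $n=2\beta+2$. Set $r=\sin\vartheta$, $n_1=N-1$ and $n_2=2\alpha+1$, so that $n=1+n_1+n_2$. With primes now denoting derivatives in $\vartheta$,
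\[
\cL f=f''+(n_1\cot\vartheta-n_2\tan\vartheta)f' .
\]
The function $f=W^{-1/\beta}$ satisfies $f\cL f=\frac n2(f'^2-f^2)+\frac1\beta$. Put
\[
h_0=f''-\tfrac1n\cL f,\qquad h_1=f'\cot\vartheta-\tfrac1n\cL f,\qquad h_2=-f'\tan\vartheta-\tfrac1n\cL f,
\]
and $\omega=\sin^{n_1}\vartheta\cos^{n_2}\vartheta$. Then $h_0+n_1h_1+n_2h_2=0$, and
\[
\omega^{-1}(\omega h_0)'-n_1h_1\cot\vartheta+n_2h_2\tan\vartheta=\tfrac{n-1}n(\cL f+nf)'=(n-1)h_0f'/f .
\]
The first equality holds for any $f$, and the second is the derivative of the equation. Consequently,
\[
(\omega f^{1-n}f'h_0)'=\omega f^{1-n}(h_0^2+n_1h_1^2+n_2h_2^2).
\]
By the first part of the proof, $f^{\pm1}$, $f'$ and $h_0$ are bounded. Integrating over $(0,\frac\pi2)$, we get $h_1=h_2=0$. Hence $f'=0$ and $W=\kappa_0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemstat}]
We use two results of Mancini and Sandeep \cite{MS}, valid for $N\ge2$ and Sobolev subcritical $p$ (see also \cite{DSWZ}). First, every positive critical point of $\EE$ in $H^1(\HH)$ is radial about some point. Second, the infimum of $A/P^{2/(p+1)}$ on $H^1(\HH)\setminus\{0\}$ is attained. These papers also prove uniqueness, but with a restriction on the parameters when $N=2$, which Lemma \ref{lemrad} avoids.

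By the maximum principle, the first result and Lemma \ref{lemrad}, a non-zero critical point of constant sign is $\pm\kappa(d)$. In particular, the solitons minimize $A/P^{2/(p+1)}$. So $\EE(f)\ge E_*$ whenever $A(f)=P(f)>0$. If $Q$ changes sign, this applies to its positive and negative parts, and $\EE(Q)\ge2E_*$.

For the kernel, we may take $d=0$. Then $\EE''(\kappa_0)=-\cL-(2\beta+2)$. The orthogonal polynomials of degree $j$ for the weight $\rho$ are eigenfunctions of $-\cL$, with eigenvalue $j(j+2\beta+1)$, and together they are complete in $L^2(\rho\,dy)$. So the kernel is spanned by $y_1,\dots,y_N$, that is, by the derivatives of $\kappa(d)$ at $d=0$.
\end{proof}

\begin{proof}[The example in Theorem \ref{th2}]
Non-constant radial profiles go back to Kavian and Weissler \cite{KW}; see also \cite{BBMW}. Since $p<5$, we can work first in dimension $2$. The radial functions of $H^1(\HH)$ embed compactly in $L^{p+1}$, so the symmetric mountain pass theorem \cite{AR} gives infinitely many radial critical points of $\EE$ (see \cite{BS}). Take a non-constant one, $W$, and extend it to $[0,1+\epsilon)$ by Lemma \ref{lemrad}.

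Write $x=(x',x'')\in\R^2\times\R^{N-2}$. The function
\[
(1-t)^{-\beta}W\Big(\frac{|x'|}{1-t}\Big)
\]
is a $C^1$ weak solution of the wave equation in $\{|x'|<(1+\epsilon)(1-t)\}$. Let $u$ be a solution of \eqref{equ} with the same data on $\{|x'|\le1+\epsilon/2,\ |x''|\le3\}$.

As in Lemma \ref{lemlor}, the two functions agree on the part of that region which lies in the domain of dependence of this set. Thus every point $x=(0,x'')$ with $|x''|<1$ is non-characteristic, with $T(x)=1$ and $w_x(y,s)=W(|y'|)$. This profile is even and non-constant, so it is not $\pm\kappa(d)$. Hence $x\in\RR\setminus\RR_0$.
\end{proof}

\end{document}
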